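# The distance to equilibrium of every conjugacy class walk on the symmetric group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to $o(1)$, the total variation distance to equilibrium of the random walk generated by any conjugacy class of $S_n$, at any time. We also determine which of these walks are mixed at the first time that every point has been moved. The main tool is a character bound whose exponent is optimal for every permutation. The results settle conjectures of Olesker-Taylor–Teyssier–Thévenin, Teyssier–Thévenin, Teyssier, and Shang–Shen–Zeng–Zhang.

## 1. Introduction

Let $\mathcal C\ne\{\mathrm{id}\}$ be a conjugacy class of $S_n$. For a class or a permutation, $f_j$ is the number of $j$-cycles, $f=f_1$ is the number of fixed points, and $k=n-f$. Let $g_1,g_2,\dots$ be independent and uniform on $\mathcal C$, and put $X_t=g_1\cdots g_t$. Let $U_t$ be the uniform law on the coset of $A_n$ containing $X_t$, and let
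$$\mathrm{TV}(t)=\|\mathrm{Law}(X_t)-U_t\|,$$
where $\|\cdot\|$ is half the $\ell^1$ norm. Let $\tau$ be the first time at which every point has been moved by some $g_i$. We write $\mathrm{ch}^\lambda$ for the irreducible characters, $d_\lambda$ for their degrees, and $\chi^\lambda=\mathrm{ch}^\lambda/d_\lambda$.

### Previous results

**Many fixed points.** Diaconis and Shahshahani [DS] proved cutoff for transpositions. Berestycki, Schramm and Zeitouni [BSZ] proved cutoff at $(n/k)\ln n$, with window $O(n)$, for $k$-cycles with $k$ fixed (in continuous time). Hough [H] extended cutoff to $k=o(n)$, and Berestycki and Şengül [BŞ] to all classes with $k=o(n)$. The limit profile was found in [T1] for transpositions and in [NO] for $k$-cycles with $k=o(n)$.

The strongest known results assume $f\ge\delta n$ for a fixed $\delta>0$. In that range Olesker-Taylor, Teyssier and Thévenin [OTT] proved, for large $n$,
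$$|\chi^\lambda(\sigma)|\le d_\lambda^{-\ln(n/f)/\ln n},\tag{1}$$
and deduced cutoff at time $\ln n/\ln(n/f)$. Teyssier [T2] then found the profile. It is conjectured in [OTT] that (1) and cutoff hold whenever $f/\sqrt n\to\infty$.

**Few fixed points.** For $f=o(n)$, the character bounds of Larsen and Shalev [LS], sharpened by Teyssier and Thévenin [TT], give the mixing time only up to a factor of about 2 in general. Sharp results are known for special families, such as classes without fixed points or without short nontrivial cycles [TT]. Conjecture 1.12 of [TT] states that $\mathrm{TV}(2)\to0$ if and only if $f=o(\sqrt n)$ and $f_2=o(n)$. Teyssier [T2, §2.1] conjectured that the correct exponent in character bounds is
$$J(\sigma)=\max_{j:\,f_j\ge1}\frac{\ln f_j}{j\ln n},$$
and proved the corresponding bound when $n-\lambda_1$ is bounded.

**The time $\tau$.** Jain and Sawhney [JS] proved that the transposition walk is mixed at time $\tau$. Shang, Shen, Zeng and Zhang [SSZZ] proved this for $k$-cycles with $k=o(n/\ln^4n)$ or $1\le n-k=o(\sqrt n)$. They conjectured it for all $2\le k\le n-1$.

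### New results

For $\theta\ge0$ and $\beta\in[0,1]$, let $Q_{\theta,\beta}$ be the law of the sequence
$$Z_j=\mathrm{Poi}\Big(\theta\beta^{j-1}+\frac{1-\beta^{2j}}j\Big)+2\,\mathrm{Poi}\Big(\frac{\beta^{2j}}{2j}\Big),\qquad j\ge1,$$
where all the Poisson variables are independent and $0^0=1$. Put $\Phi(\theta,\beta)=\|Q_{\theta,\beta}-Q_{0,0}\|$ and $\Phi(\infty,\beta)=1$. In particular $\Phi(\theta,0)=\|\mathrm{Poi}(1+\theta)-\mathrm{Poi}(1)\|$.

**Theorem 1.** Take any sequence of nontrivial classes and any times $t=t_n\ge2$. Put $\theta_n=n(f/n)^t$. Put $\beta_n=2f_2/n$ if $t=2$, and $\beta_n=0$ if $t\ge3$. If $\theta_n\to\theta\in[0,\infty]$ and $\beta_n\to\beta$, then
$$\mathrm{TV}(t)\to\Phi(\theta,\beta).$$
Consequently,
$$\sup_{\mathcal C\neq\{\mathrm{id}\}}\ \sup_{t\ge3}\ \Big|\mathrm{TV}(t)-\big\|\mathrm{Poi}\big(1+n(f/n)^t\big)-\mathrm{Poi}(1)\big\|\Big|\to0,$$
and $\mathrm{TV}(2)\to0$ if and only if $f=o(\sqrt n)$ and $f_2=o(n)$.

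A class has at most $n!/(n-1)$ elements, so $\mathrm{TV}(1)\to1$ always. Thus all classes and all times are covered. As an example, take involutions with $f\sim n^{9/10}$. The earlier bounds place the mixing time between 10 and 21. Theorem 1 gives $\mathrm{TV}(9)\to1$, $\mathrm{TV}(10)\to\|\mathrm{Poi}(2)-\mathrm{Poi}(1)\|$ and $\mathrm{TV}(11)\to0$.

**Theorem 2.** For any sequence of nontrivial classes with $f\ge1$,
$$\Delta:=\sum_t\mathbb P(\tau=t)\,\big\|\mathrm{Law}(X_t\mid\tau=t)-U_t\big\|\to0\quad\Longleftrightarrow\quad f_2=o(n+f^2).$$
In particular, the conjecture of [SSZZ] holds for all $2\le k\le n-1$.

If $f=0$, then $\tau=1$ and the walk is not mixed at time $\tau$.

**Theorem 3.** There are absolute constants $C,K$ such that the following hold for $n\ge4$ and $\sigma\in S_n$.

(a) Every $\lambda\vdash n$ satisfies $|\mathrm{ch}^\lambda(\sigma)|\le d_\lambda^{\,J(\sigma)+C/\ln n}$. Some $\lambda$ with $d_\lambda>1$ satisfies $|\mathrm{ch}^\lambda(\sigma)|\ge d_\lambda^{\,J(\sigma)-1/\ln n}$.

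(b) If $f\ge K\sqrt n$, then (1) holds for every $\lambda\vdash n$.

The case $f\ge\delta n$ of Theorems 1 and 3(b) is due to [T2] and [OTT]. We include a proof of that case because Theorem 2 needs a stronger form of (1).

We use standard facts about symmetric functions [M, Ch. I] and Jucys–Murphy elements [OV]. The only other input is the Fomin–Lulov bound [FL]: if $\iota\in S_{2m}$ is an involution without fixed points and $\rho\vdash 2m$, then
$$\mathrm{ch}^\rho(\iota)^2\le 4^m\binom{2m}m^{-1}d_\rho\le(2m+1)\,d_\rho.\tag{FL}$$

## 2. Notation and dimensions

Put $L=\ln n$ and $u=\ln(n/f)$, so that $u\ge k/n$. The letters $C,c$ denote positive constants that may change from line to line. The number of standard tableaux of shape $\lambda/\rho$ is $d_{\lambda/\rho}$. An integer $m$ has at most $e^{3\sqrt m}$ partitions.

We identify characters with symmetric functions. The value at $\sigma$ of a product is a sum over all ways of distributing the cycles of $\sigma$ among the factors, with the correct total sizes. Each summand is the product of the values of the factors.

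The *level* of $\lambda$ is $r=n-\max(\lambda_1,\lambda_1')$, and we put
$$B=B(\lambda)=(\ln d_\lambda)/L.$$
Since $\mathrm{ch}^{\lambda'}=\mathrm{sgn}\cdot\mathrm{ch}^\lambda$, we assume $\lambda_1\ge\lambda_1'$ when bounding characters, and write $\lambda=(n-r,\mu)$ with $\mu\vdash r$. From $d_\lambda\le\binom nrd_\mu\le n^r/\sqrt{r!}$ we get
$$B\le r-\frac{\ln r!}{2L}.\tag{2}$$

Let $(a_1,\dots,a_q\mid b_1,\dots,b_q)$ be the Frobenius coordinates of $\lambda$, so that $q\le\sqrt n$. Cut $\lambda$ into *pieces*. The $i$-th row piece is $\{(i,j)\in\lambda:j\ge i\}$, of size $a_i+1$. The $i$-th column piece is $\{(j,i)\in\lambda:j>i\}$, of size $b_i$.

Let $\nu_1=\lambda_1,\nu_2,\dots$ be the sizes of the nonempty pieces. Each value occurs at most twice, and $\nu_i\le n/2$ for $i\ge2$. Write $\nu(x)$ for the size of the piece containing the box $x$, and put
$$H=\sum_i\nu_i\ln(n/\nu_i).$$
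A standard tableau is determined by the sets of entries in the pieces. Hence the multinomial theorem, applied with the probabilities $\nu_i/n$, gives
$$d_{\lambda/\rho}\le e^H\prod_{x\in\rho}\frac{\nu(x)}n\qquad(\rho\subset\lambda).\tag{3}$$
In particular $\ln d_\lambda\le H$. The following converse is essentially the bound of [TT] on the virtual degree of [LS].

**Lemma 4.** If $r\ge1$, then $H\le\ln d_\lambda+CB$, $\ q^2\le CB$, and $B\ge c\min(r,\sqrt nL)$.

*Proof.* We may assume that $n$ is large. Put $W=\sum_{i\ge2}\min(\nu_i,\sqrt nL)\ge\min(r,\sqrt nL)$. Treating $\nu_i\le n^{3/4}$ and $n^{3/4}<\nu_i\le n/2$ separately gives $W\le CH/L$. Since $a_i,b_i\ge q-i$, we have $W\ge q(q-1)$, and so $q^2\le2W$. It now suffices to prove $H\le\ln d_\lambda+CW$, because this yields $H\le2\ln d_\lambda$ and then $W\le CB$.

The function $\ln m!-m\ln m+m$ is increasing and at most $1+\ln m$. Hence $H\le\ln(n!/\prod\nu_i!)+W$. Let $\mathrm{hk}(x)$ be the hook length of $x$, and let $\mathrm{len}(x)$ count the boxes of that hook lying in the piece of $x$. On a piece of size $\nu$, the function len takes the values $1,\dots,\nu$. By the hook length formula,
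$$\ln\frac{n!}{\prod\nu_i!}-\ln d_\lambda=\sum_x\ln\frac{\mathrm{hk}(x)}{\mathrm{len}(x)}.$$

Outside the $q\times q$ Durfee square we have $\mathrm{hk}\le\mathrm{len}+q$. So any $m$ such boxes of one piece contribute at most
$$\ln\binom{m+q}q\le\min\big(m+q,\ q\ln(m+1)\big).\tag{4}$$
In the first row, only boxes adjacent to the second row piece contribute. The total outside the square is therefore at most $2W+2q^2$.

For a box $(i,j)$ inside the square, $\mathrm{hk}/\mathrm{len}$ is at most $(b_j+q)/(q-j+1)$ if $i\le j$, and at most $(a_i+q)/(q-i+1)$ if $i>j$. These boxes contribute at most
$$\sum_{j}q\ln(1+b_j/q)+\sum_{i\ge2}q\ln(1+a_i/q)+2q\ln(q^q/q!)\le W+2q^2.\qquad\square$$

Lemma 4 gives $B\ge c\sqrt r\ln r$. There are at most $2e^{3\sqrt r}$ diagrams of level $r$, so
$$\lim_{R\to\infty}\ \sup_n\sum_{\lambda\vdash n:\ r>R}e^{-B(\lambda)}=0.\tag{5}$$

## 3. The optimal exponent

The following inequality is the main new tool.

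**Lemma 5.** Give the piece of size $\nu_i$ any weight $x_i>0$. Then
$$|\mathrm{ch}^\lambda(\sigma)|\le q!\ \prod_ix_i^{-\nu_i}\ \prod_{j\ge1}\Big(\sum_ix_i^j\Big)^{f_j}.$$

*Proof.* First consider a hook $(a\mid b)$, a permutation $\pi\in S_{a+b+1}$, and $y,z\ge0$. We claim that
$$|\mathrm{ch}^{(a|b)}(\pi)|\,y^{a+1}z^b\le\prod_j(y^j+z^j)^{f_j(\pi)}.\tag{6}$$
The right side equals $\sum_mN_m\,y^{a+b+1-m}z^m$, where $N_m$ counts the $\pi$-invariant sets of size $m$. The character $h_{a+b+1-m}e_m$ has absolute value at most $N_m$ at $\pi$. By Pieri's rule,
$$s_{(a|b)}=\sum_{i=0}^b(-1)^ih_{a+1+i}e_{b-i}=\sum_{i=0}^a(-1)^ih_{a-i}e_{b+1+i}.$$
If $y\ge z$, use the first expansion and $y^{a+1}z^b\le y^{a+1+i}z^{b-i}$. If $y<z$, use the second and $y^{a+1}z^b\le y^{a-i}z^{b+1+i}$. This proves (6).

Now let $y_i,z_i$ be the weights of the $i$-th row and column pieces, with weight 0 for an empty piece. Giambelli's formula is
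$$s_\lambda=\sum_{w\in S_q}\mathrm{sgn}(w)\prod_is_{(a_i|b_{w(i)})}.$$
Evaluate one product at $\sigma$, multiply by $\prod_iy_i^{a_i+1}z_i^{b_i}$, and apply (6) to each factor. Summing over all distributions of the cycles gives at most $\prod_j\big(\sum_i(y_i^j+z_{w(i)}^j)\big)^{f_j}$, which does not depend on $w$. $\square$

**Proof of Theorem 3(a).** We may assume $r\ge1$. Put $\alpha=J+1/L$ and $x_i=(\nu_i/n)^\alpha$. If $j\alpha\ge1$, then $\sum_ix_i^j\le1$. If $j\alpha<1$, put $y=n^{j\alpha-1}$ and $\omega_i=(\ln\nu_i)/L$. Since $y^\omega\le1-\omega+y$ for $\omega\in[0,1]$,
$$\sum_ix_i^j-1=n^{-j\alpha}\sum_i\nu_i(y^{\omega_i}-y)\le n^{-j\alpha}H/L.$$
By the definition of $J$, we have $\sum_jf_jn^{-j\alpha}\le\sum_je^{-j}<1$. Lemmas 5 and 4, together with $J\le1$, give
$$\ln|\mathrm{ch}^\lambda(\sigma)|\le q^2+(J+2/L)H\le J\ln d_\lambda+CB.$$
This is the upper bound.

For the lower bound, suppose first that $J\le1/L$. The sum $\sum_\lambda\mathrm{ch}^\lambda(\sigma)^2$ is the order of the centralizer of $\sigma$, which exceeds 2. So some nonlinear character takes a nonzero integer value at $\sigma$, and this suffices.

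If $J>1/L$, choose $j$ with $f_j=n^{jJ}>2$. The permutation character on $j$-subsets is $1+\sum_{i=1}^j\mathrm{ch}^{(n-i,i)}$, and its value at $\sigma$ is at least $f_j$. So some $\lambda=(n-i,i)$ with $1\le i\le j$ satisfies
$$\mathrm{ch}^\lambda(\sigma)\ge f_j/(2j)\ge(n^j)^{J-1/L}\ge d_\lambda^{\,J-1/L}.\qquad\square$$

## 4. Low level and small support

Expanding the Jacobi–Trudi determinant along its first row gives $s_\lambda=\sum_i(-1)^ih_{n-r+i}\,s_{\mu/1^i}$. Equivalently,
$$\mathrm{ch}^\lambda(\sigma)=\sum_{S:\ \sigma S=S,\ |S|\le r}(-1)^{r-|S|}\,\mathrm{ch}^{\mu/1^{r-|S|}}(\sigma|_S).\tag{7}$$
Each skew character here is a sum of distinct $\mathrm{ch}^\rho$ with $\rho\subset\mu$, and has degree at most $d_\mu$. Taking $\sigma=\mathrm{id}$ and summing a geometric series gives
$$d_\lambda\ge\frac12\binom nrd_\mu\qquad(r\le n/4).\tag{8}$$

**Lemma 6.** If $1\le r\le f/4$, then $|\chi^\lambda(\sigma)|\le(f/n)^r\exp(3r^2k/f^2)$. If moreover $f\ge\sqrt n$, then $\chi^\lambda(\sigma)=(f/n)^r\big(1+O_r(k/f^2)\big)$.

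The second statement also appears in [T2].

*Proof.* In (7), let $T$ be the intersection of $S$ with the support of $\sigma$. The terms with $T=\emptyset$ sum to $d_{(f-r,\mu)}$. For $N\ge2r$, the hook length formula gives
$$d_{(N-r,\mu)}=\frac{d_\mu}{r!}\prod_{i=1}^r(N-l_i),\qquad l_i=\mu_i+r-i\in[0,2r).$$
Thus these terms contribute to $\chi^\lambda(\sigma)$ the amount
$$\prod_{i=1}^r\frac{f-l_i}{n-l_i}=\Big(\frac fn\Big)^r\prod_{i=1}^r\Big(1-\frac{l_ik}{f(n-l_i)}\Big)\in[0,(f/n)^r].$$

Put $z=r/(f-r)\le1/3$. By (8), the terms with a given $T\ne\emptyset$ have total absolute value at most
$$d_\mu\sum_{i\ge0}\binom f{r-|T|-i}\le\frac32d_\mu\binom frz^{|T|}\le3d_\lambda(f/n)^rz^{|T|}.$$
Also $\sum_{T\ne\emptyset}z^{|T|}\le(1+z^2)^{k/2}-1\le e^{r^2k/f^2}-1$. Both claims follow, the first by using $1+3(e^y-1)\le e^{3y}$. $\square$

Let $|\sigma|$ be the least number of transpositions with product $\sigma$, so that $|\sigma|\ge k/2$. The next bound has the shape of the one in [FŚ], but we need its leading constant to be 1.

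**Lemma 7.** If $f>0$ and $\zeta:=(n-r)/f+\sqrt{k/f}\le1$, then $|\chi^\lambda(\sigma)|\le\zeta^{|\sigma|}$.

*Proof.* Let $\kappa\subset\lambda$ have size $N$, and let $x$ be a corner of $\kappa$. Let $P$ be the projection of the representation $\kappa$ onto its $S_{N-1}$-component $\kappa-x$. Put $\psi(\pi)=\psi_{\kappa,x}(\pi)=\mathrm{tr}(P\pi)/d_{\kappa-x}$.

The function $\psi$ is invariant under conjugation by $S_{N-1}$ and equals $\chi^{\kappa-x}$ on $S_{N-1}$. The function $\chi^\kappa$ is a convex combination of the $\psi_{\kappa,x}$. The Jucys–Murphy element $\sum_{a<N}(a\,N)$ acts on the image of $P$ by the content of $x$, so
$$\Big|\sum_{a<N}\psi\big(\pi\,(a\,N)\big)\Big|\le(n-r)|\psi(\pi)|.\tag{9}$$

We prove the following by induction on $j=0,\dots,k$. *If $N\ge f+j$ and $\pi\in S_N$ moves at most $j$ points, then $|\chi^\kappa(\pi)|\le\zeta^{|\pi|}$. If moreover $\pi$ moves $N$, then $|\psi(\pi)|\le\zeta^{|\pi|}$.*

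The case $j=0$ is trivial. Assume the claim for $j-1$ and let $N\ge f+j$. Then $|\psi(\pi')|\le\zeta^{|\pi'|}$ for every $\pi'$ moving at most $j-1$ points. Indeed, this is the hypothesis for $\kappa$ if $\pi'$ moves $N$, and for $\kappa-x$ otherwise.

Let $\pi$ move exactly $j$ points, including $N$. Put $a_0=\pi(N)$, $\pi'=\pi\,(a_0\,N)$ and $E=\mathrm{supp}(\pi)\setminus\{a_0\}$. Then $\pi'$ is supported in $E$, and $|\pi'|=|\pi|-1$. There are at least $f$ points $a\notin E$, and for each of them $\pi'(a\,N)$ is $S_{N-1}$-conjugate to $\pi$. For $a\in E\setminus\{N\}$, the permutation $\pi'(a\,N)$ is supported in $E$ and has length at least $|\pi|-2$. Applying (9) to $\pi'$ gives
$$f|\psi(\pi)|\le(n-r)\zeta^{|\pi|-1}+k\zeta^{|\pi|-2}\le f\zeta^{|\pi|}.$$
The bound for $\chi^\kappa$ follows by conjugating so that $N$ is moved and averaging over $x$. This completes the induction. Now take $\kappa=\lambda$ and $j=k$. $\square$

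## 5. More than $\sqrt n$ fixed points

**Proposition 8.** For every $M\ge1$ there is $K$ such that, whenever $f\ge K\sqrt n$ and $r\ge K$,
$$\ln|\chi^\lambda(\sigma)|\le-uB\,(1+M/L).$$

*Proof.* Assume $\sigma\ne\mathrm{id}$. Put $A=f/\sqrt n$ and $v=\ln A$, so that $u+v=L/2$. We first choose a large constant $u_0=u_0(M)$, and then take $K$ large in terms of $u_0$. Note that $n\ge K^2$.

**Case 1: $r\le A$.** We have $k/n\le\min(1,u)$, and either $u\ge L/4$ or $A\ge n^{1/4}$. So for large $K$,
$$\frac k{nA}\le\frac u{20L}.\tag{10}$$
Lemma 6 and (2) then give, for all $1\le r\le A$,
$$\ln|\chi^\lambda(\sigma)|\le-uB-\frac uL\Big(\frac{\ln r!}2-\frac{3r}{20}\Big).\tag{11}$$
For $r\ge K$ the bracket is at least $Mr\ge MB$.

**Case 2: $r>A$ and $u\ge u_0$.** The number $\Lambda=uv/L\ge\min(u,v)/4$ is as large as we wish. Apply Lemma 5 with
$$x_i=\min\big(\nu_i/f,\ \sqrt{\nu_i/n}\big).$$
Then $x_1\le1$, and $\sum_ix_i^j\le1$ for $j\ge2$. With $w_i=\ln(n/\nu_i)$, we have
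$$\ln(1/x_i)=(1-u/L)w_i-\gamma_i,\qquad\text{where }\gamma_i=\min(u\ln\nu_i,\ vw_i)/L\ge0.$$
In both minima, the first entry is the smaller one when $\nu_i<A^2$, and the second otherwise. By Lemma 4,
$$\ln|\chi^\lambda(\sigma)|\le-uB+CB+\sum_{i\ge2}(fx_i-\nu_i\gamma_i).$$
We divide the indices $i\ge2$ into three groups.

- If $\nu_i\ge A^2$, then $\ln2\le w_i\le2u$ and $\gamma_i=vw_i/L\ge\Lambda w_i/L$. The function $e^{w/2-u}/w$ is convex and at most $1/u$ at both ends of this interval. Hence $fx_i/\nu_i=e^{w_i/2-u}\le w_i/u=\gamma_i/\Lambda$.
- If $A^{1/3}\le\nu_i<A^2$, then $fx_i=\nu_i$ and $\gamma_i\ge\Lambda/3\ge\Lambda w_i/(3L)$.
- If $\nu_i<A^{1/3}$, then $fx_i=\nu_i$. These pieces have total size at most $2A^{2/3}$.

For $\Lambda\ge6$, the first two groups satisfy $fx_i-\nu_i\gamma_i\le-\nu_i\gamma_i/2\le-\Lambda\nu_iw_i/(6L)$. Moreover $\nu_1w_1\le r\le\sum_{i\ge2}\nu_iw_i/\ln2$, so $\sum_{i\ge2}\nu_iw_i\ge H/3\ge BL/3$. Therefore
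$$\ln|\chi^\lambda(\sigma)|\le-uB+CB-\Lambda B/18+\Lambda A^{2/3}.$$
Lemma 4 gives $B\ge cA$. For large $u_0$ and $K$, the right side is thus at most $-uB-MB$, which suffices because $u\le L$.

**Case 3: $r>A$ and $u<u_0$.** Put $\delta=e^{-u_0}$ and $\eta=\delta^2/30$. Then $f\ge\delta n$ and $r\ge\delta\sqrt n$. It suffices to prove $\ln|\chi^\lambda(\sigma)|\le-(1+c)uB$ for large $n$, with $c=c(\delta)>0$. Let $\varepsilon=\varepsilon(\eta)>0$ be small.

*Case 3a: $r\le\eta n$.* Lemma 6 gives $\ln|\chi^\lambda(\sigma)|\le-0.9\,ur$, while (2) gives $B\le(3/4+o(1))r$.

*Case 3b: $r>\eta n$ and $k\le\varepsilon n$.* For $y\in[\eta,1]$ we have $1-y\le e^{-(1+\eta/2)y}$. So for small $\varepsilon$, the number $\zeta$ of Lemma 7 is at most $e^{-(1+\eta/3)r/n}$. Also $k/n\ge(1-\varepsilon)u$. Hence $\ln|\chi^\lambda(\sigma)|\le-(1+\eta/4)ur/2$ for small $\varepsilon$, while (2) gives $B\le(1/2+o(1))r$.

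*Case 3c: $r>\eta n$ and $k>\varepsilon n$.* With $x_i=\nu_i/n$ we have $\sum_ix_i^j\le(1-\eta)^{j-1}$. Lemmas 4 and 5 then give $\ln|\chi^\lambda(\sigma)|\le CB-\eta\varepsilon n/2$. This is at most $-2uB$ if $B\le c'n$, for a small $c'=c'(\delta)$. If $B>c'n$, then since $u\ge\varepsilon$ it suffices to prove
$$\ln|\chi^\lambda(\sigma)|\le-2uB+o(n).\tag{12}$$

As in [OTT], we separate the fixed points by the branching rule. The restriction of $\sigma$ to its support has $J\le1/2$, so Theorem 3(a) gives
$$|\chi^\lambda(\sigma)|\le\sum_{\rho\subset\lambda,\ |\rho|=k}d_\rho^{2/3}\,d_{\lambda/\rho}/d_\lambda.\tag{13}$$
Put $\ell=\lceil L\rceil$, $\Gamma=\{(i,j)\in\lambda:i,j>\ell\}$ and $m=|\Gamma|$. Then $\Gamma$ is a translated Young diagram, made of pieces of size at most $n/\ell$. Call the remaining pieces *outer*; there are at most $2\ell$ of them.

Let $D$ count the fillings of $\lambda$ by $1,\dots,n$ that are standard on $\Gamma$ and on each outer piece. Then $d_\lambda\le D\le(2\ell+1)^n\sqrt{m!}$, so $B\le m/2+o(n)$. The ratio $D/d_\lambda$ is the product of $\mathrm{hk}/\mathrm{len}$ over the outer pieces. Each piece has at most $q$ boxes in the Durfee square, so (4) gives $D/d_\lambda\le(n+1)^{4q\ell}=e^{o(n)}$.

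Put $j_0=\lceil n/\sqrt{\ln\ell}\,\rceil=o(n)$. If $|\rho\cap\Gamma|\ge j_0$, then (3) and Lemma 4 give $d_{\lambda/\rho}/d_\lambda\le\exp(Cn-n\sqrt{\ln\ell})$. Since $d_\rho d_{\lambda/\rho}\le d_\lambda$, each term of (13) is at most $(d_{\lambda/\rho}/d_\lambda)^{1/3}$. So for large $n$ these $\rho$ contribute at most $e^{-u_0n}\le e^{-um}$ in total.

The other $\rho$ contribute at most the proportion of standard tableaux that have fewer than $j_0$ entries $\le k$ in $\Gamma$. Among all $D$ fillings, the set of entries in $\Gamma$ is a uniform $m$-subset. If $m>j_0$, the corresponding proportion of fillings is at most $\binom m{j_0}(f/n)^{m-j_0}=e^{-um+o(n)}$. If $m\le j_0$, the bound $e^{-um+o(n)}$ is trivial. Multiplying by $D/d_\lambda$ gives $|\chi^\lambda(\sigma)|\le e^{-um+o(n)}$, which proves (12). $\square$

**Proof of Theorem 3(b).** Inequality (1) says that $\ln|\chi^\lambda(\sigma)|\le-uB$. For $r\ge K$, use Proposition 8 with $M=1$. For $2\le r<K$, use (11), whose bracket is positive. For $r=1$, we have $|\chi^\lambda(\sigma)|=(f-1)/(n-1)\le e^{-u}$ and $B\le1$. The case $r=0$ is trivial. $\square$

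## 6. At most order $\sqrt n$ fixed points

**Proposition 9.** Fix $\theta<\infty$ and $\beta<1$. There are $c,K>0$, depending on $\theta$ and $\beta$, such that $\mathrm{ch}^\lambda(\sigma)^2\le e^{-cr}d_\lambda$ whenever $f^2\le\theta n$, $2f_2\le\beta n$ and $r\ge K$.

*Proof.* **Step 1: two general bounds.** For arbitrary $\sigma$ and $\lambda$, let $d_*\le d_\lambda$ be the largest $d_\rho$ with $\rho\subset\lambda$ and $|\rho|=2f_2$. We claim that, uniformly in $\sigma$ and $\lambda$,
$$|\mathrm{ch}^\lambda(\sigma)|\le e^{o(n)}\,n^f\,d_\lambda^{2/5}d_*^{1/10},\tag{14}$$
$$|\mathrm{ch}^\lambda(\sigma)|\le e^{o(n)}\,(2n)^{f/4}\,d_\lambda^{1/2}.\tag{15}$$
We take the error $o(n)$ to be nondecreasing in $n$, so that it also applies to smaller symmetric groups.

Suppose first that $f=0$. Write $\sigma=\iota\times\pi$, where $\iota$ consists of the 2-cycles. In terms of Littlewood–Richardson coefficients,
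$$\mathrm{ch}^\lambda(\sigma)=\sum_{\rho,\kappa}c^\lambda_{\rho\kappa}\,\mathrm{ch}^\rho(\iota)\,\mathrm{ch}^\kappa(\pi),$$
a sum of $e^{o(n)}$ terms. Since $J(\pi)\le1/3$, Theorem 3(a) gives $|\mathrm{ch}^\kappa(\pi)|\le Cd_\kappa^{0.35}$.

Let $q'$ be the side of the Durfee square of $\kappa$. Adding the pieces of $\kappa$ one at a time shows, by Pieri's rule, that $s_\kappa$ occurs in a product of $2q'$ functions $h_i$ and $e_i$. By Pieri's rule again, $c^\lambda_{\rho\kappa}$ is at most the number of chains of $2q'$ diagrams of prescribed sizes. Thus $c^\lambda_{\rho\kappa}\le e^{6q'\sqrt n}$.

If $q'\le n^{1/4}$, this is $e^{o(n)}$. Otherwise $|\kappa|\ge\sqrt n$, and Lemma 4 gives
$$6q'\sqrt n\le C\sqrt{n\ln d_\kappa/L}\le0.05\ln d_\kappa+Cn/L.$$
In both cases $c^\lambda_{\rho\kappa}\le e^{o(n)}d_\kappa^{0.05}$. By (FL), each term is therefore at most $e^{o(n)}d_\rho^{1/2}d_\kappa^{2/5}$ in absolute value. Nonzero terms have $\rho\subset\lambda$ and $d_\rho d_\kappa\le d_\lambda$. This proves (14) and (15) when $f=0$.

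In general, remove the fixed points one at a time by the branching rule. This produces at most $n^f$ terms, each indexed by a subdiagram of $\lambda$, and (14) follows. A diagram has at most $\sqrt{2n}$ corners $x$, so Cauchy–Schwarz gives $\sum_xd_{\lambda-x}^{1/2}\le(2n)^{1/4}d_\lambda^{1/2}$. Iterating this gives (15).

**Step 2: $r\le\eta n$, for a small $\eta=\eta(\beta)$.** Apply (15) to each irreducible constituent in (7). With $x=\sqrt{r/n}\le 1$,
$$|\mathrm{ch}^\lambda(\sigma)|\le e^{o(r)}d_\mu^{1/2}\sum_{\sigma S=S}x^{|S|-r}(2r)^{f_1(\sigma|_S)/4}\le e^{o(r)}d_\mu^{1/2}x^{-r}\exp\Big((2r)^{1/4}xf+x^2f_2+\frac{x^3n}3\Big).$$
The last exponent is at most $O_\theta(r^{3/4})+\beta r/2+\sqrt\eta\,r/3$. By (8), $d_\lambda\ge e^{-o(r)}d_\mu\,(e(1-\eta)n/r)^r$. Hence
$$\ln\frac{\mathrm{ch}^\lambda(\sigma)^2}{d_\lambda}\le r\big(\beta-1+\sqrt\eta-\ln(1-\eta)\big)+o(r).$$
This is at most $-cr$ for small $\eta$ and large $r$.

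**Step 3: $r>\eta n$.** Since $n^f=e^{o(n)}$, by (14) it suffices to show $d_*\le e^{-cn}d_\lambda$. Let $\kappa\subset\lambda$ have size $N\ge(1-\eta/2)n$. Its rows and columns have length at most $(1-\eta/2)N$, so
$$|\chi^\kappa((1\,2))|=\binom N2^{-1}\Big|\sum_i\binom{\kappa_i}2-\sum_i\binom{\kappa'_i}2\Big|\le1-\eta/2.$$
Thus both eigenspaces of a transposition have dimension at most $(1-\eta/4)d_\kappa$. Any diagram obtained by removing two boxes from $\kappa$ occurs, as an $S_{N-2}$-module, in one of these eigenspaces.

Now descend from $\lambda$ to a subdiagram of size $2f_2\le\beta n$, two boxes at a time. Each of the first $\lfloor\min(\eta/2,1-\beta)\,n/2\rfloor$ steps multiplies the dimension by at most $1-\eta/4$. Removing further boxes does not increase it. $\square$

## 7. Proof of Theorem 1

Let $V_t$ be the set of points fixed by all of $g_1,\dots,g_t$. In terms of falling factorials,
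$$\mathbb E(|V_t|)_m=(n)_m\big((f)_m/(n)_m\big)^t\le\theta_n^m.\tag{16}$$
So $|V_t|$ has mean $\theta_n$ and variance at most $\theta_n$. If $\theta=\infty$, then $f_1(X_t)\to\infty$ in probability, while $f_1$ has bounded mean under $U_t$. Hence $\mathrm{TV}(t)\to1$.

Assume $\theta<\infty$. Passing to subsequences, we may assume that one of the following holds:

- (i) $f/\sqrt n\to\infty$, which forces $t\ge3$;
- (ii) $f=O(\sqrt n)$ and $t\ge3$, which forces $\theta=0$;
- (iii) $t=2$, so that $f^2/n\to\theta$.

Put $F_\lambda=\mathbb E\,\mathrm{ch}^\lambda(X_t)=d_\lambda\chi^\lambda(\mathcal C)^t$. As in [T1], we treat high and low levels separately.

**High levels.** We claim that, if $\beta<1$,
$$\lim_{R\to\infty}\limsup_{n\to\infty}\sum_{\lambda:\ r>R}F_\lambda^2=0.\tag{17}$$
In case (i), $tu=L-\ln\theta_n$, so Proposition 8 with large $M$ gives $|F_\lambda|\le e^{-B}$ for $r\ge K$. In case (ii), $J\le1/2+O(1/L)$, so Theorem 3(a) gives $|F_\lambda|\le d_\lambda^{-1/4}\le e^{-B}$ for large $n$. In both cases (5) applies. In case (iii), Proposition 9, with slightly larger $\theta$ and $\beta$, gives $|F_\lambda|\le e^{-cr}$ for $r\ge K$. This proves (17).

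**Low levels.** For $\iota\in S_r$ with $\iota^2=\mathrm{id}$, put $w(\iota)=\theta^{f_1(\iota)/2}\beta^{f_2(\iota)}$. We claim that, for fixed $\mu\vdash r$,
$$F_{(n-r,\mu)}\to G_\mu:=\frac1{r!}\sum_{\iota,\iota'}w(\iota)w(\iota')\,\mathrm{ch}^\mu(\iota\iota').\tag{18}$$
This is trivial for $r=0$, so let $r\ge1$.

In cases (i) and (ii), $\beta=0$ and $G_\mu=\theta^rd_\mu/r!$. In case (i) with $\theta>0$, (10) gives $tk/f^2\to0$. So (18) follows from Lemma 6 and $d_\lambda\sim n^rd_\mu/r!$. In case (i) with $\theta=0$, Theorem 3(b) gives $|F_\lambda|\le\theta_n^B\to0$. In case (ii), $|F_\lambda|\le d_\lambda^{-1/4}\to0$.

In case (iii), all but $o(n^{r/2})$ of the sets $S$ in (7) have size $r$ and consist of fixed points and 2-cycles. Counting them gives
$$n^{-r/2}\,\mathrm{ch}^\lambda(\mathcal C)\to\frac1{r!}\sum_\iota w(\iota)\,\mathrm{ch}^\mu(\iota).$$
So $F_\lambda\to\big(\sum_\iota w(\iota)\mathrm{ch}^\mu(\iota)\big)^2/(r!\,d_\mu)$. This equals $G_\mu$, because $\sum_\iota w(\iota)\iota$ is central in the group algebra.

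**Short cycles.** Let $p_j$ be the power sums, and put $p_\pi=\prod_jp_j^{f_j(\pi)}$. For $\pi\in S_n$,
$$\prod_j(1+p_j)^{f_j(\pi)}=\sum_{\pi S=S}p_{\pi|_S}=\sum_\rho s_\rho\sum_{\pi S=S,\ |S|=|\rho|}\mathrm{ch}^\rho(\pi|_S).$$
For $n\ge2|\rho|$, Pieri's rule shows that the inner sum equals $\sum_\mu\mathrm{ch}^{(n-|\mu|,\mu)}(\pi)$, over those $\mu$ for which $\rho/\mu$ is a horizontal strip. So by (18), coefficient by coefficient,
$$\mathbb E\prod_j(1+p_j)^{f_j(X_t)}\to\Big(\sum_{i\ge0}h_i\Big)\sum_\mu G_\mu s_\mu=\exp\Big(\sum_j\frac{p_j}j\Big)\sum_{r\ge0}\frac1{r!}\sum_{\iota,\iota'\in S_r}w(\iota)w(\iota')\,p_{\iota\iota'}.$$

A pair of involutions decomposes into alternating paths and alternating cycles. On $j$ labelled points there are $j!$ paths. Each has weight $\theta\beta^{j-1}$, and $\iota\iota'$ acts on it as a $j$-cycle. On $2j$ labelled points there are $(2j-1)!$ cycles. Each has weight $\beta^{2j}$, and $\iota\iota'$ acts on it as two $j$-cycles. By the exponential formula, the limit equals
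$$\prod_j\exp\Big(\Big(\frac1j+\theta\beta^{j-1}\Big)p_j+\frac{\beta^{2j}}{2j}p_j^2\Big)=\mathbb E\prod_j(1+p_j)^{Z_j}.$$

Thus all joint factorial moments converge. The $Z_j$ have entire generating functions, so $(f_1,\dots,f_R)(X_t)$ converges in law to $(Z_1,\dots,Z_R)$ for each $R$. Under $U_t$, the same computation applies with $G_\mu=0$ for $\mu\ne\emptyset$, and the limit is the corresponding marginal of $Q_{0,0}$. Hence the distance between the two laws of $(f_1,\dots,f_R)$ tends to a number $\Phi_R$, and $\Phi_R\uparrow\Phi(\theta,\beta)$ as $R\to\infty$.

**Conclusion.** It follows that $\liminf\mathrm{TV}(t)\ge\Phi(\theta,\beta)$. If $\beta=1$, this finishes the proof, because $\Phi(\theta,1)=1$. Indeed, by Borel–Cantelli, $Z_j\ge2$ holds infinitely often under $Q_{\theta,1}$ and only finitely often under $Q_{0,0}$.

Let $\beta<1$. By Fourier inversion, the density of $X_t$ with respect to $U_t$ is $\varphi=\frac12\sum_\lambda F_\lambda\mathrm{ch}^\lambda$. On the coset, $\lambda$ and $\lambda'$ contribute equally. So by (7), the terms of level at most $R$ are functions of $f_1,\dots,f_R$. Orthogonality of characters gives
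$$\mathbb E_{U_t}\big(\varphi-\mathbb E_{U_t}[\varphi\mid f_1,\dots,f_R]\big)^2\le\frac12\sum_{\lambda:\ r>R}F_\lambda^2.\tag{19}$$
Together with (17), this yields $\mathrm{TV}(t)\to\Phi(\theta,\beta)$.

The two consequences follow by taking subsequences. For the first, $\Phi(\cdot,0)$ is continuous on $[0,\infty]$. For the second, $\Phi(\theta,\beta)=0$ only if $\theta=\beta=0$, since $Z_1$ has mean $1+\theta$ and variance $1+\theta+\beta^2$. $\square$

**Remark.** If $f/\sqrt n\to\infty$ and $\theta_n\to0$, then Theorem 3(b) and (5) give $\sum_{r\ge1}F_\lambda^2\le\sum_{r\ge1}\theta_n^{2B}\to0$. So the cutoff conjectured in [OTT] also holds in $L^2$.

## 8. Proof of Theorem 2

Write $\theta_n(t)=n(f/n)^t$. Since $\{\tau\le t\}=\{V_t=\emptyset\}$, (16) gives
$$\mathbb P(\tau\le t)\le1/\theta_n(t),\qquad\mathbb P(\tau>t)\le\theta_n(t).\tag{20}$$
Suppose that $t\ge2$ and $\theta_n(t)\to\theta\in(0,\infty)$. Then $f\ge c\sqrt n$ and $tk/(fn)=O(L/f)\to0$. So for fixed $m$,
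$$\Big(\frac{f-m}{n-m}\Big)^t\sim\frac\theta n.\tag{21}$$
By (16), $|V_t|$ converges in law to $\mathrm{Poi}(\theta)$. Hence $\mathbb P(\tau\le t)\to e^{-\theta}$. By (20), this also holds when $\theta=0$.

**Lemma 10.** In the setting of Theorem 1, if $\theta<\infty$ and $\beta=0$, then $\|\mathrm{Law}(X_t\mid\tau\le t)-U_t\|\to0$.

*Proof.* For $\theta=0$ this follows from Theorem 1, so let $\theta>0$. The density of $Q_{\theta,0}$ with respect to $Q_{0,0}$ is $e^{-\theta}(1+\theta)^{Z_1}$. So (17), (19) and the convergence of short cycles give, for every fixed $K$,
$$\mathbb E_{U_t}\big[\,|\varphi-e^{-\theta}(1+\theta)^{f_1}|\,;\ f_1\le K\big]\to0.\tag{22}$$
Following [JS], we use inclusion–exclusion over the untouched points:
$$\mathbb P(X_t=\pi,\ \tau\le t)=\sum_{S\subset\mathrm{Fix}(\pi)}(-1)^{|S|}\,\mathbb P(S\subset V_t)\,\mathbb P(X_t=\pi\mid S\subset V_t).$$
Let $|S|=m\le K$. By (21), $\mathbb P(S\subset V_t)\sim\theta^m/(n)_m$. Conditionally on $S\subset V_t$, we have the walk on the other $n-m$ points generated by $\mathcal C$ with $m$ fixed points deleted. By (21), that walk has the same limiting parameters $(\theta,0)$, so (22) applies to it.

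For $\pi$ in the coset with $f_1(\pi)=j\le K$, substituting these approximations gives
$$\frac2{n!}\sum_{m=0}^j\binom jm(-\theta)^me^{-\theta}(1+\theta)^{j-m}=\frac2{n!}e^{-\theta}.$$
The total error over all such $\pi$ is $o(1)$, because $\sum_{|S|\le K}\mathbb P(S\subset V_t)$ is bounded. So the conditional law agrees with $U_t$ on $\{f_1\le K\}$, up to $o(1)$ in $\ell^1$. Finally, $U_t(f_1>K)\le2/K$, and $K$ is arbitrary. $\square$

**Sufficiency.** Assume $f\ge1$ and $f_2=o(n+f^2)$. Passing to subsequences, we may assume that either $k\ge cn$ or $k=o(n)$.

*Suppose $k\ge cn$.* We claim that
$$\varepsilon_n:=\sup_t\big\|\mathbb P(X_t\in\cdot\,,\ \tau\le t)-\mathbb P(\tau\le t)\,U_t\big\|\to0.$$
Times $t\le1$ contribute nothing, since $\tau\ge2$. Along sequences with $\theta_n(t)\to\infty$, use (20). Along sequences with $t\ge2$ and $\theta_n(t)$ converging to a finite limit, use Lemma 10. It applies also when $t=2$, because then $f^2=O(n)$ and so $f_2=o(n)$. This proves the claim.

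Multiplication by $g_t$ maps $U_{t-1}$ to $U_t$ and does not increase the norm. Subtracting the event $\{\tau\le t-1\}$ from $\{\tau\le t\}$ therefore shows that each term of $\Delta$ is at most $2\varepsilon_n$. By (20), all but $2/K$ of the mass of $\tau$ lies on $O_{c,K}(1)$ values of $t$. Since $K$ is arbitrary, $\Delta\to0$.

*Suppose $k=o(n)$.* Fix $K$, and let $t_0$ be the first time with $\theta_n(t_0)\le K$. Then $t_0\to\infty$, and $\mathbb P(\tau\le t_0)\le2/K$ for large $n$. By (16), the probability that some step after $t_0$ moves two previously untouched points is at most
$$\sum_{t\ge t_0}\theta_n(t)^2(k/n)^2\le K^2k/n\to0.$$
So the disjoint events $E_{t,x}=\{V_{t-1}=\{x\},\ \tau=t\}$ with $t>t_0$ have total probability at least $1-2/K-o(1)$.

Condition on $E_{t,x}$. Then $X_{t-1}$ is the walk on the other $n-1$ points, conditioned to have moved all of them. Its parameter is at most $\theta_n(t-1)\le K$. By Lemma 10 and a subsequence argument, its law is within $o(1)$, uniformly in $t$, of the uniform law on the permutations of the appropriate sign that fix $x$.

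The step $g_t$ is conditionally independent of $X_{t-1}$, and $g_t^{-1}(x)$ is uniform among the points other than $x$. Given $g_t$, the law of $X_t$ is within $o(1)$ of $U_t$ conditioned to map $g_t^{-1}(x)$ to $x$. Averaging over $g_t$ gives $U_t$ conditioned not to fix $x$, which is within $1/n$ of $U_t$. By convexity, $\Delta\le2/K+o(1)$, and so $\Delta\to0$.

**Necessity.** If $f_2/(n+f^2)\not\to0$, then along a subsequence $f^2/n\to\theta<\infty$ and $2f_2/n\to\beta>0$. Since $\tau\ge2$, we have $\mathbb P(\tau=2)\to e^{-\theta}>0$. If $X_2$ has no fixed point, then $\tau=2$. So the convergence of short cycles gives
$$\mathbb P\big(f_1(X_2)=0\mid\tau=2\big)\to e^\theta\,\mathbb P(Z_1=0)=e^{-1+\beta^2/2}.$$
Under $U_2$ this probability tends to $e^{-1}$. Hence $\Delta\not\to0$. $\square$
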